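# Rational torsion of every order in polylogarithmic genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every integer $N\ge 3$ is the order of a rational point on an absolutely simple Jacobian over $\mathbb Q$ of any prescribed dimension $g\ge C(\log N)^4(\log\log N)^6$. The previous bound for general $N$ was linear in $N$. Hence the torsion primes of $g$-dimensional abelian varieties over $\mathbb Q$ are not bounded by any polynomial in $g$. For hyperelliptic curves we obtain genus $O(\sqrt N)$.

## 1. Introduction

Mazur determined the rational torsion of elliptic curves over $\mathbb Q$, and the torsion conjecture predicts a uniform bound in each dimension $g$. Flynn [F1, F2] asked how fast the available rational torsion grows with $g$. The best previous results that I know are the following.

* **All orders up to a bound.** Flynn conjectured that, for some constant $\kappa$, every $N\le\kappa g$ is the order of a rational point on a hyperelliptic Jacobian of dimension $g$. Leprévost [L2] proved this with $\kappa=3$. Sadek and Suluyer [SS1] added certain $N\in[3g,4g+1]$.
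* **Special orders.** For even $g$, Flynn [F2] realized every $N\in[g^2+2g+1,\,g^2+3g+1]$. Other quadratic sequences are due to Leprévost [L1], to Patterson, van der Poorten and Williams [PPW], and to Sadek and Suluyer [SS2], who reach $4g^2+2g-2$.

Products of Jacobians give much larger composite orders, and modular Jacobians have large cuspidal groups. To my knowledge, neither source has been shown to give a prime order superpolynomial in the dimension. We show that superpolynomial growth holds for all orders simultaneously.

**Theorem A.** There is an absolute constant $C$ with the following property. Let $N\ge3$ and $g\ge C(\log N)^4(\log\log N)^6$ be integers. Then there are infinitely many smooth projective curves of genus $g$ over $\mathbb Q$, pairwise non-isomorphic over $\overline{\mathbb Q}$, whose Jacobians $J$ have a rational point of exact order $N$ and satisfy $\operatorname{End}(J_{\overline{\mathbb Q}})=\mathbb Z$.

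**Corollary B.** There is $c>0$ such that, for all large $g$, every positive integer
$$N\le \exp\!\big(c\,g^{1/4}(\log g)^{-3/2}\big)$$
is the order of a rational point on an absolutely simple Jacobian of dimension $g$ over $\mathbb Q$. The same holds over $\mathbb Q(t)$ with a non-isotrivial Jacobian.

Thus no bound polynomial in $g$ can hold in the torsion conjecture, even for points of prime order on absolutely simple Jacobians. The corollary also bounds from below the constant in the uniform boundedness theorem of Looper and Yap [LY] over function fields.

For hyperelliptic curves we prove a weaker bound, which still improves Leprévost's $N/3$.

**Theorem C.** Every sufficiently large $N$ is the order of a rational point on the Jacobian of a hyperelliptic curve over $\mathbb Q$ of genus at most $5\sqrt N+1$. If $[8N,8N+16]$ contains no square, the genus can be taken at most $\sqrt{N/2}+1$.

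We prove no upper bound on torsion, and we do not claim that the exponent $4$ is optimal.

### The method

Scherr and Thompson [ST] classify the monic quartic polynomial Pell equations that are solvable over $\mathbb Z$. Their key tool is a correspondence going back to Abel (see [AR]): a solution of $p^2-Dq^2=1$ is a unit $p+q\sqrt D$ on an affine curve, and its divisor makes the divisor at infinity torsion. Our construction resembles this in that a unit makes a divisor at infinity torsion.

Our unit is
$$f=\frac{\prod_{j=1}^n(z-j)^{\gamma_j}}{\prod_{i=1}^n(x-i)^{\gamma_i}}.\tag{1}$$
Like a Pell unit, it is inverted by an involution, here $x\leftrightarrow z$. We construct curves that meet the lines $x=i$ and $z=j$ only at their crossings, in such a way that the zeros and poles of $f$ cancel there. The divisor at infinity then has order $\sum\gamma_i$. The genus depends on the heights of the *ratios* $\gamma_i/\gamma_j$, and these can be small even when the coprime integers $\gamma_i$ are huge.

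For positive integers $\delta_1,\dots,\delta_n$, with repetitions allowed, put
$$\Delta=\max\delta_i,\qquad \sigma=\sum_i\frac1{\delta_i},\qquad L=\operatorname{lcm}(\delta_i),\qquad \gamma_i=\frac L{\delta_i},\qquad M=\sum_i\gamma_i=L\sigma .$$
Note that $\gcd(\gamma_1,\dots,\gamma_n)=1$ and $\sigma\Delta\ge1$.

**Theorem D.** For every integer $g\ge10^7\sigma^2\Delta^4$, the conclusion of Theorem A holds with $N=M$.

Section 2 deduces Theorem A from Theorem D. Sections 3–5 prove Theorem D and Corollary B. Section 6 proves Theorem C.

## 2. Egyptian fractions

**Lemma 1.** For all large $N$ there are $\delta_1,\dots,\delta_n$ with
$$N\mid M,\qquad \Delta\ll\log N\log\log N,\qquad \sigma\ll\log\log N .$$

*Proof.* Put $a=2\log N$ and $b=2\log a$. Let $Q$ be the product of the primes $q\le b$, and let $k$ be their number. Let $P$ be the product of the primes $p\in(b,a]$. By the prime number theorem, $Q\ge a$ and $PQ\ge N$ for large $N$.

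We first observe:

$(*)$ If $c\in\mathbb Z$ and $c/Q\ge k$, then $c/Q$ is a sum of fractions $1/q$ with $q\le b$ prime, in which each such $q$ occurs.

Indeed, the Chinese remainder theorem gives integers $1\le r_q\le q$ such that $c/Q-\sum r_q/q$ is an integer. This integer is nonnegative, so it is a sum of copies of $1/2$.

Put $\beta=k+(k+1)\sum_{p\mid P}1/p$, and let $N'$ be the least multiple of $N$ with $N'\ge\beta PQ$. Then $N'/(PQ)\le\beta+1$. For each prime $p\mid P$ choose an integer $c_p\in[kQ,kQ+p)$ with $c_pP/p\equiv N'\pmod p$. For some integer $c_1$ we then have
$$\frac{N'}{PQ}=\frac{c_1}Q+\sum_{p\mid P}\frac1p\cdot\frac{c_p}Q .$$
Since $k\le c_p/Q\le k+1$, the choice of $\beta$ gives $c_1/Q\ge k$.

Apply $(*)$ to $c_1/Q$ and to each $c_p/Q$. We obtain $N'/(PQ)=\sum1/\delta_i$, where the $\delta_i$ run through all the numbers $q$ and $pq$, with repetitions. Hence $L=PQ$, $M=N'$ and $\Delta\le ab$. The estimates of Chebyshev and Mertens give
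$$\sigma\le\beta+1\ll\frac b{\log b}\log\log a\ll b .\qquad\square$$

For these $\delta_i$ we have $\sigma^2\Delta^4\ll(\log N)^4(\log\log N)^6$. A point of order $M$ has a multiple of order $N$, so Theorem D implies Theorem A for large $N$. For the finitely many remaining $N$, take $n=N$ and all $\delta_i=1$, and enlarge $C$.

## 3. The family of curves

Fix the $\delta_i$ and an integer $g\ge10^7\sigma^2\Delta^4$. Let $d$ be the least positive integer with $0.498\,d^2\ge g$. Put $\pi_i=1/(\sigma\delta_i)$, so that $\sum\pi_i=1$. Then
$$d\ge3000\,\sigma\Delta^2,\qquad d\pi_i\ge3000\,\Delta .\tag{2}$$

### 3.1. Contact orders

**Lemma 2.** There are integers $m_{ij}$, for $1\le i,j\le n$, such that
$$\sum_jm_{ij}=d,\qquad \gamma_im_{ij}=\gamma_jm_{ji},\qquad 0.999\,d\pi_j<m_{ij}<1.001\,d\pi_j .$$

*Proof.* For $0\le i,j\le n$ put $t_i=\sum_{l\le i}1/\delta_l$ and $b_{ij}=\lfloor d\,t_it_j/\sigma\rfloor$. For $i,j\ge1$ define
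$$\mu_{ij}=b_{ij}-b_{i-1,j}-b_{i,j-1}+b_{i-1,j-1}.$$
This matrix is symmetric, and $|\mu_{ij}-d\pi_j/\delta_i|<2$. Its $i$-th row sum is $\lfloor dt_i\rfloor-\lfloor dt_{i-1}\rfloor$, which differs from $d/\delta_i$ by less than $1$. Set
$$m_{ij}=\delta_i\mu_{ij}\quad(i\ne j),\qquad m_{ii}=\delta_i\mu_{ii}+\Big(d-\delta_i\sum_j\mu_{ij}\Big).$$
The row sums equal $d$. For $i\ne j$, the number $\gamma_im_{ij}=L\mu_{ij}$ is symmetric in $i$ and $j$. Finally, $|m_{ij}-d\pi_j|<3\Delta\le0.001\,d\pi_j$ by (2). $\square$

### 3.2. Singularities and the genus

Say that a power series in $u,v$ has *type* $(a,b)$ if it equals $cu^a+c'v^b$, with $cc'\ne0$, plus terms $u^pv^q$ with $p/a+q/b>1$. We use three standard facts about such germs.

* **(S1)** On each branch, $a\operatorname{ord}u=b\operatorname{ord}v$.
* **(S2)** A single toric modification, defined over $\mathbb Q$, resolves all germs of type $(a,b)$. The multiplicities of the exceptional curves in the total transform depend only on $(a,b)$.
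* **(S3)** The delta invariant is $\nu(a,b)=\frac12\big((a-1)(b-1)+\gcd(a,b)-1\big)$.

For (S1) and (S2), take a regular subdivision of the positive quadrant containing the ray through $(b,a)$. The strict transform meets only the exceptional curve of that ray. It does so transversally, at the $\gcd(a,b)$ simple roots of a binomial. Then (S3) is Milnor's formula [Mi, Theorem 10.5], since the Milnor number is $(a-1)(b-1)$.

Put
$$g_0=(d-1)^2-\sum_{i,j}\nu(m_{ji},m_{ij}).$$
We have $(a-1)(b-1)\le2\nu(a,b)\le ab$. By Lemma 2 and (2), $m_{ij}-1>0.998\,d\pi_j$, so the sum lies between $0.498\,d^2$ and $0.5011\,d^2$. Also $(d-1)^2\ge0.9993\,d^2$. Together with the choice of $d$, this gives
$$0.497\,d^2\le g\le0.498\,d^2\le g_0\le0.502\,d^2 .$$

By Gauss's theorem, every nonnegative integer is a sum of three triangular numbers. So there are integers $k_1,k_2,k_3\ge1$ with
$$g_0-g=\sum_{r=1}^3\binom{k_r}2=\sum_{r=1}^3\nu(k_r,k_r).\tag{3}$$
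Since $g_0-g\le0.005\,d^2$, each $k_r\le0.1\,d+1$. Define
$$K=\sum_r(k_r+1),\qquad s_i=\lceil0.6\,d\pi_i\rceil,\qquad e=d-\sum_is_i .$$
Then $s_i\le0.61\,d\pi_i$ and $K\le 0.3\,d+6$. Hence, for all indices,
$$m_{lj}\ge s_j,\qquad \frac{s_i}{m_{ji}}+\frac{s_j}{m_{ij}}>1,\qquad e\ge0.39\,d\ge K+3 .\tag{4}$$

### 3.3. The equations

We regard polynomials in $x,z$ of bidegree at most $(d,d)$ as sections of $\mathcal O(d,d)$ on $\mathbb P^1\times\mathbb P^1$. The *grid* is the union of the lines $x=i$ and $z=j$ for $1\le i,j\le n$. Put $Q_r=(-r,-r)$ for $r=1,2,3$. Let $U\subset\mathbb P^1\times\mathbb P^1$ be the complement of the grid and these three points. Write $\mathfrak m_P$ for the maximal ideal at a point $P$.

**Lemma 3.** There is an affine subspace $\mathcal A=F_1+W$ of $H^0(\mathcal O(d,d))$, defined over $\mathbb Q$, with the following properties over $\mathbb C$.

1. For every $F\in\mathcal A$, the curve $F=0$ meets the grid only at the points $(i,j)$.
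2. Every $F\in\mathcal A$ has type $(m_{ji},m_{ij})$ at $(i,j)$, in the coordinates $u=x-i$, $v=z-j$.
3. Every $F\in\mathcal A$ has type $(k_r,k_r)$ at $Q_r$.
4. For distinct $P,P'\in U$, the space $W$ surjects onto $\mathcal O_P/\mathfrak m_P^3$ and onto $\mathcal O_P/\mathfrak m_P^2\oplus\mathcal O_{P'}/\mathfrak m_{P'}^2$, after trivializing $\mathcal O(d,d)$ locally.

*Proof.* Put
$$R_i(T)=\prod_j(T-j)^{m_{ij}},\qquad S(T)=\prod_i(T-i)^{s_i},\qquad S_i(T)=\frac{S(T)}{(T-i)^{s_i}} .$$
For $G$ of bidegree at most $(e,e)$, consider
$$F=\sum_{l=1}^n\big(S_l(x)R_l(z)+R_l(x)S_l(z)\big)+S(x)S(z)\,G(x,z).\tag{5}$$

We have $F(i,z)=S_i(i)R_i(z)$. This polynomial has degree exactly $d$, and its roots lie in $\{1,\dots,n\}$. The same holds for $F(x,j)$. This proves property 1, including at infinity.

At $(i,j)$, the term $S_i(x)R_i(z)$ is a unit times $v^{m_{ij}}$, and $R_j(x)S_j(z)$ is a unit times $u^{m_{ji}}$. By the first inequality in (4), every other term of (5) is divisible by $u^{s_i}v^{s_j}$. The second inequality in (4) now gives property 2.

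Let $B(T)=\prod_r(T+r)^{k_r+1}$. The ring $\mathbb Q[x,z]/(B(x),B(z))$ is spanned by monomials of degree less than $K$ in each variable, and it surjects onto $\prod_r\mathcal O_{Q_r}/\mathfrak m_{Q_r}^{k_r+1}$. Also, $S(x)S(z)$ is a unit at each $Q_r$. So we can choose $G$ over $\mathbb Q$ such that (5) is congruent to $(x+r)^{k_r}+(z+r)^{k_r}$ modulo $\mathfrak m_{Q_r}^{k_r+1}$ for each $r$. Call the resulting polynomial $F_1$.

Let $W$ consist of all $S(x)S(z)G$ where $G$ has bidegree at most $(e,e)$ and lies in each $\mathfrak m_{Q_r}^{k_r+1}$. Then property 3 holds.

Given $P,P'\in U$, choose forms $h_r$ of bidegree $(1,1)$ that vanish at $Q_r$ but not at $P$ or $P'$. Then $W$ contains
$$S(x)S(z)\prod_rh_r^{k_r+1}\cdot H^0\big(\mathcal O(e-K,e-K)\big).$$
The fixed factor is nonzero at $P$ and $P'$, and $e-K\ge3$. Forms of degree at least $3$ on $\mathbb P^3$ realize arbitrary $2$-jets at one point and arbitrary $1$-jets at two points. Property 4 follows by the Segre embedding. $\square$

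Apply (S2) at all the points $(i,j)$ and $Q_r$. This gives a smooth projective surface $X\to\mathbb P^1\times\mathbb P^1$ over $\mathbb Q$. The strict transforms $C_F$ of the curves $F=0$ are linearly equivalent, so they form a flat projective family $\mathcal C\to\mathcal A$. Each $C_F$ has only finitely many points outside $U$, and it is smooth at all of them.

**Lemma 4.** The $F$ for which $C_F$ is singular form an irreducible hypersurface $\mathcal D\subset\mathcal A_{\mathbb C}$. For general $F\in\mathcal D$, the only singularity of $C_F$ is one ordinary node.

*Proof.* Let $\rho=\dim\mathcal A$. The non-smooth locus of $\mathcal C\to\mathcal A$ is
$$I=\{(P,F)\in U\times\mathcal A: F\in\mathfrak m_P^2\}.$$
By Lemma 3(4), $I$ is a bundle of affine spaces of dimension $\rho-3$ over $U$. So $I$ is irreducible of dimension $\rho-1$. Its image $\mathcal D$ is closed because the family is proper.

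Again by Lemma 3(4), the pairs in $I$ with degenerate Hessian form a set of dimension at most $2+(\rho-4)$. Those for which $F$ has a second singular point in $U$ form a set of dimension at most $4+(\rho-6)$. Both dimensions are less than $\rho-1$. Hence $I\to\mathcal D$ is generically injective, and both assertions follow. $\square$

Put $\mathcal A^\circ=\mathcal A\setminus\mathcal D$. This open set is defined over $\mathbb Q$.

## 4. The unit and the order of the divisor at infinity

We use Bertini's theorem in the following form [La, Theorem 3.3.1]. If $Y$ is an irreducible complex variety and $Y\to\mathbb P^r$ is a morphism whose image has dimension at least $2$, then the preimage of a general hyperplane is irreducible.

By Lemma 3(4), the linear system spanned by $F_1$ and $W$ defines an injective morphism from $U$ to a projective space. Up to scaling, its general member is a general element of $\mathcal A$. So the general $C_F$ is irreducible. The family is smooth and proper over the connected base $\mathcal A^\circ$. Hence for every $F\in\mathcal A^\circ$ the curve $C_F$ is connected, and it is the normalization of $F=0$. By (S3) and (3), its genus is
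$$(d-1)^2-\sum_{i,j}\nu(m_{ji},m_{ij})-\sum_r\nu(k_r,k_r)=g .$$

Let $D_x$ and $D_z$ be the polar divisors of $x$ and $z$ on $C_F$. Both have degree $d$. Put
$$\xi_F=[D_x-D_z]\in J_F:=\operatorname{Jac}(C_F).$$
This point is rational whenever $F$ is.

**Proposition 5.** For all $F\in\mathcal A^\circ$ we have $M\xi_F=0$. For $F$ in a dense Zariski open subset of $\mathcal A^\circ$, the order of $\xi_F$ is exactly $M$.

*Proof.* Restrict the function $f$ of (1) to $C_F$. At a point above $(i,j)$, Lemma 3(2) and (S1) give
$$m_{ji}\operatorname{ord}(x-i)=m_{ij}\operatorname{ord}(z-j).$$
Since $\gamma_im_{ij}=\gamma_jm_{ji}$, it follows that
$$\operatorname{ord}f=\gamma_j\operatorname{ord}(z-j)-\gamma_i\operatorname{ord}(x-i)=0 .$$
The curve meets the grid nowhere else. The numerator and denominator of $f$ both have degree $M$, so
$$\operatorname{div}f=M(D_x-D_z).\tag{6}$$

Now let $U_0=U\cap\mathbb A^2$, and let $Y\to U_0$ be the finite étale cover $t^M=f$. Since $\gcd(\gamma_i)=1$, the function $f$ is not an $\ell$-th power in $\mathbb C(x,z)$ for any prime $\ell$. So $Y$ is irreducible, by Kummer theory. By Bertini's theorem, the preimage in $Y$ of $C_F\cap U_0$ is irreducible for general $F$. That is, $t^M-f$ is irreducible over $\mathbb C(C_F)$.

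Suppose that $(M/\ell)\xi_F=0$ for such an $F$ and some prime $\ell\mid M$. By (6), $f$ is then an $\ell$-th power in $\mathbb C(C_F)$. This contradicts the irreducibility of $t^M-f$. $\square$

## 5. Absolute simplicity

We adapt the classical monodromy argument for Lefschetz pencils. Fix a complex fibre $C_F$ over $\mathcal A^\circ$. Let $V=H_1(C_F,\mathbb Q)$, with its intersection form, and let $\Gamma$ be the image of $\pi_1(\mathcal A^\circ(\mathbb C))$ in $\operatorname{Sp}(V)$.

**Lemma 6.** The group $\Gamma$ is infinite. Every endomorphism of $V\otimes\mathbb Q_2$ that commutes with a finite-index subgroup of $\Gamma$ is a scalar.

*Proof.* The space $\mathcal A(\mathbb C)$ is simply connected and $\mathcal D$ is irreducible. So $\pi_1(\mathcal A^\circ(\mathbb C))$ is generated by the conjugates of a small loop around a general point of $\mathcal D$. By Lemma 4 and the Picard–Lefschetz formula, this loop acts as
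$$T=1+c\,\langle\,\cdot\,,v\rangle v$$
for some $c\ne0$ and a vanishing cycle $v\in V$. Therefore every vector orthogonal to the orbit $\Gamma v$ is $\Gamma$-invariant.

The total space $\mathcal C^\circ$ over $\mathcal A^\circ$ is smooth and connected. It is also rational, because by Lemma 3(4) the variety $\{(P,F)\in U\times\mathcal A:F(P)=0\}$ is an affine bundle over $U$. So a smooth compactification of $\mathcal C^\circ$ has $H^1=0$.

Deligne's global invariant cycle theorem [D, Théorème 4.1.1] says that this $H^1$ surjects onto $H^1(C_F,\mathbb Q)^\Gamma$. By Poincaré duality, $V^\Gamma=0$. Hence $\Gamma v$ spans $V$. In particular $v\ne0$, so $T$ has infinite order.

Let $\phi$ commute with a finite-index subgroup of $\Gamma$. Each conjugate $T'$ of $T$ has a positive power in that subgroup, and $T'^k=1+k(T'-1)$. So $\phi$ commutes with every $T'$, and hence with $\Gamma$. It preserves the image of $T-1$, so $\phi v=\lambda v$ for a scalar $\lambda$. Then $\phi=\lambda$ on $\Gamma v$, and therefore everywhere. $\square$

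*Proof of Theorem D.* Let $\mathcal G$ be the image of the étale fundamental group of $\mathcal A^\circ_{\mathbb Q}$ acting on the $2$-adic Tate module of the relative Jacobian. It is a compact $2$-adic Lie group containing $\Gamma$.

We use Serre's form of Hilbert's irreducibility theorem for such groups [Se, §10.6]. It says that, for all $F\in\mathcal A^\circ(\mathbb Q)$ outside a thin set, the image of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acting on the Tate module of $J_F$ is all of $\mathcal G$. Since $\mathcal A$ is an affine space, these $F$ are Zariski dense.

For such an $F$, each endomorphism of $(J_F)_{\overline{\mathbb Q}}$ is defined over a number field, so it commutes with a finite-index subgroup of $\mathcal G$. By Lemma 6 it acts as a scalar. The algebra $\operatorname{End}((J_F)_{\overline{\mathbb Q}})\otimes\mathbb Q_2$ acts faithfully on the rational Tate module, so $\operatorname{End}((J_F)_{\overline{\mathbb Q}})=\mathbb Z$.

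Intersecting with the open set of Proposition 5 leaves a Zariski dense set of rational $F$ for which, in addition, $\xi_F$ has order $M$. Suppose these $F$ gave only finitely many geometric isomorphism classes of curves. Then the moduli map $\mathcal A^\circ\to\mathcal M_g$ would be constant. Since $g\ge2$, the group $\Gamma$ would be finite, contrary to Lemma 6. $\square$

*Proof of Corollary B.* For $N\ge3$ in the stated range and $g$ large, we have $(\log N)^4(\log\log N)^6\le c^4g$. So Theorem A applies if $c$ is small. Orders $1$ and $2$ follow from order $4$.

Over $\mathbb Q(t)$, restrict the family to the line through two of the rational points found above whose curves are geometrically non-isomorphic. By Proposition 5 and specialization, the generic Jacobian has a point of order $M$ and geometric endomorphism ring $\mathbb Z$. The two chosen Jacobians have unique principal polarizations, so they are non-isomorphic by Torelli's theorem. Hence the generic Jacobian is not isotrivial. $\square$

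## 6. Hyperelliptic curves

Here we use the technique of Flynn and Leprévost: two norm identities give two relations among a few points on the curve. The new feature is that four variants of one family cover almost all integers. The notation of this section is independent of the preceding ones.

**Proposition 7.** Let $j\ge4$, $e\in\{0,1,2,3\}$ and $1\le l\le j-e$. Put $n=2j+2-e$ and $N=nj+l$. Then some hyperelliptic curve over $\mathbb Q$ of genus at most $j$ has a rational point of order $N$ on its Jacobian.

*Proof.* Work over $k=\mathbb Q(\tau)$, and put
$$\alpha=\frac{\tau^{j+1}-1}{\tau-1},\qquad\beta=1-\alpha=-\tau\,\frac{\tau^j-1}{\tau-1},\qquad\lambda=\alpha x+\beta,\qquad x_0=-\frac\beta\alpha .$$
The polynomial $x^{j+1}-\lambda$ vanishes at $1$ and at $\tau$, but not at $0$ or $x_0$. Factor it as $wuV$, where $w\in\{1,x-1\}$ and $u\in\{1,x-\tau\}$ are chosen so that $\deg w+2\deg u=e$.

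Put $s=j+1-e-l\ge1$ and $U=\mu x^su$, with $\mu\in k^\times$ chosen so that $U(x_0)=V(x_0)$. Then $\deg V-\deg U=l$, $\deg(wV^2)=n$ and $s+j+1=n-l$. Since $wUV=\mu x^s(x^{j+1}-\lambda)$, we can define
$$D=w^2(V+U)^2-4\mu wx^{n-l}=w^2(V-U)^2-4\mu wx^s\lambda .$$
This polynomial is monic of even degree $2h=n+\deg w\le2j+2$. It has a simple root at $x_0$, and also at $1$ if $w\ne1$. So the smooth model $C$ of $y^2=D$ is geometrically irreducible of genus at most $j$.

We name the following points and divisors on $C$:

* $Z$ is the point above $x_0$.
* $E$ is the point above $1$ if $w\ne1$, and $E=0$ otherwise.
* $P$ and $\bar P$ are the points above $0$ with $y=-w(0)V(0)$ and $y=w(0)V(0)$, respectively.
* $Q$ and $\bar Q$ are the points at infinity with $y/x^h=-1$ and $y/x^h=1$, respectively.

The functions $\phi_\pm=y+w(V\pm U)$ have norms $4\mu wx^{n-l}$ and $4\mu wx^s\lambda$. They are nonzero at $\bar P$ and have poles of order $h$ at $\bar Q$. Hence
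$$\operatorname{div}\phi_+=E+(n-l)P+lQ-h(Q+\bar Q),$$
$$\operatorname{div}\phi_-=E+Z+sP+(l+j)Q-h(Q+\bar Q).$$
It follows that the function
$$\Phi=\frac{\phi_+^2}{w\lambda^n}\Big(\frac{\phi_-}{\phi_+}\Big)^{2n}$$
has divisor $2N(Q-P)$.

Since $s,l\ge1$, the ratio $\phi_-/\phi_+$ takes the value $1$ at both $\bar P$ and $\bar Q$. Using $w(0)u(0)V(0)=-\beta$, we obtain
$$\frac{\Phi(\bar P)}{\Phi(\bar Q)}=\frac{\alpha^n\beta^{2-n}}{w(0)u(0)^2}.\tag{7}$$

Let the order of $[Q-P]$ be $2N/m$. Then $\Phi$ is a constant times an $m$-th power in $k(C)$, so (7) is an $m$-th power in $\mathbb Q(\tau)$. But (7) vanishes to order $n$ at a primitive $(j+1)$-th root of unity, and to order $2-n$ at a primitive $j$-th root of unity. Hence $m\mid2$, and $[Q-P]$ has order $N$ or $2N$.

Specialize $\tau$ to a rational number at which $C$ has good reduction. In residue characteristic zero this preserves the orders of torsion points. So $[Q-P]$ or its double gives a rational point of order $N$. Since $N>12$, the genus is at least $2$ by Mazur's theorem. $\square$

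*Proof of Theorem C.* Choose $j$ with
$$2j^2-j<N\le2(j+1)^2-(j+1)=2j^2+3j+1 .$$
Then $j\le\sqrt{N/2}+1$. Proposition 7 covers $N$ unless
$$N-2j^2\in\{-2,\,-1,\,0,\,j-1,\,j,\,2j,\,3j+1\}.$$
In each of these cases, $8N=r^2-c$ for integers $r,c$ with $0\le c\le16$. Call an integer $N$ with such a representation *exceptional*. This proves the second assertion.

Now let $N$ be large and exceptional. If $c\ge1$, the least square that is at least $200N$ is $(5r)^2=200N+25c$. So $25N$ is not exceptional. If $c=0$, then $16N$ is not a square. In that case either $2N$ is not exceptional or, by the previous case, $50N$ is not. Applying the second assertion to this multiple of $N$ gives genus at most $5\sqrt N+1$. $\square$
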